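\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}

\title[Lebesgue spectrum with simple saddles]{Lebesgue spectrum for smooth area-preserving flows with simple saddles and translation surfaces with nested large cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed orientable surface of genus at least two carries a real-analytic area-preserving flow which has only non-degenerate saddles, has no saddle connections, and has Lebesgue spectrum of countable multiplicity. Smooth flows with these properties are dense among the flows with non-degenerate saddles and no saddle connections, although almost every flow in this class has singular spectrum.

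In genus two we exhibit a single foliation on which the spectrum is decided by the two saddles: it is singular if they are isomorphic, and countable Lebesgue otherwise. The proof uses the hyperelliptic involution to compute the shear across a nested sequence of cylinders of area close to one.
\end{abstract}

\maketitle

This paper concerns the spectrum of smooth area-preserving (or \emph{locally Hamiltonian}) flows on closed surfaces of genus $g\geq2$ whose fixed points are \emph{simple}, that is non-degenerate, saddles, and which have no saddle connections. Katok, Sinai and Stepin \cite{KSS} asked in 1975 whether a flow with only simple saddles can be mixing, and they expected that it cannot. For almost every flow this was confirmed by Scheglov \cite{Sch} in genus two with isomorphic saddles and by Ulcigrai \cite{Ul} in general. The typical spectrum is moreover singular. This was proved by Fr\k{a}czek and Lema\'nczyk \cite{FL} for a model over rotations, by Chaika, Fr\k{a}czek, Kanigowski and Ulcigrai \cite{CFKU} in genus two with isomorphic saddles, and by Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} in every genus.

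Much less is known about \emph{all} flows in this class. The ergodic ones are weakly mixing \cite{KOZ}. Chaika and Wright \cite{CW} constructed a mixing example in genus five, without determining its spectrum. Countable Lebesgue spectrum was obtained for flows on the torus by Fayad, Forni and Kanigowski \cite{FFK}, but their method needs a strongly degenerate fixed point. A simple saddle produces only logarithmic shear, with opposite signs on its two sides. It has thus remained open whether a flow with only simple saddles can have any absolutely continuous spectrum. The multiplicity problem for these flows is also listed as open in \cite{FKU}.

We prove that such flows can have countable Lebesgue spectrum, in every genus.

\section{Main results}

\subsection{Lebesgue spectrum in every genus}
Spectral properties always refer to the functions of zero mean.

\begin{thm}[Lebesgue spectrum with simple saddles]\label{thm:main}
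Every closed orientable surface of genus $g\geq2$ carries a real-analytic flow, preserving a real-analytic area form, whose fixed points are $2g-2$ simple saddles, which has no saddle connections, and which has countable Lebesgue spectrum.
\end{thm}

The condition on the genus is necessary. An ergodic flow has no centers. So if its fixed points are non-degenerate and $g\leq1$, it is a flow on the torus without fixed points, and such flows are not mixing \cite{Ka80}. Since Lebesgue spectrum implies mixing, the case $g=2$ also gives a positive answer to \cite[Problem 1.3]{CW}, which asks for a mixing flow of this kind in genus two.

A locally Hamiltonian flow is given by an area form $\Omega$ and a closed $1$-form $\eta$ (see \S\ref{sec:flows}). By \cite{FKU}, the flows of Theorem~\ref{thm:main} belong to a set of measure zero. Nevertheless, singularity of the spectrum does not hold on any open set.

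\begin{thm}[Density]\label{thm:dense}
Let $\Omega$ be a smooth area form on a closed surface of genus $g\geq2$, and let $\eta_0$ be a closed Morse $1$-form without saddle connections. Every $C^\infty$ neighbourhood of $\eta_0$ contains a closed Morse form without saddle connections whose flow has countable Lebesgue spectrum.
\end{thm}

\subsection{A spectral dichotomy in genus two}
Each simple saddle $p$ has an invariant $c(p)>0$, the coefficient of the logarithm in the time needed to pass it. As in \cite{CFKU}, two saddles are \emph{isomorphic} if their invariants agree. Changing $\Omega$ keeps the orbits and changes these invariants freely.

\begin{thm}[Dichotomy]\label{thm:dich}
On a surface of genus two there is a closed real-analytic Morse form $\eta$, with two saddles and no saddle connections, such that for every smooth area form $\Omega$ the flow of $(\eta,\Omega)$ has
\begin{itemize}
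\item[$(i)$] countable Lebesgue spectrum, if the saddles are not isomorphic;
\item[$(ii)$] purely singular spectrum, if they are isomorphic.
\end{itemize}
\end{thm}

Part $(ii)$ is an application of the method of \cite{CFKU}. The new statement is $(i)$.

\subsection{Strategy of the proof}
The starting point is the key idea of \cite{CFKU}. Suppose that a cylinder of area close to one is almost parallel to the flow. The hyperelliptic involution preserves the cylinder and exchanges the two saddles. Hence the saddles contribute with opposite signs to the \emph{shear}, the derivative across the cylinder of the time needed to go around it. For isomorphic saddles the contributions cancel, and this leads to singular spectrum.

We use the same symmetry when the cancellation fails. It shows that the shear is $c(p_2)-c(p_1)$ times a quantity which can be computed at one saddle. We construct a surface with a sequence of large cylinders, each crossing the previous one exactly once, for which this quantity is very large. The shear is acquired while passing the boundary of the previous cylinder, and this takes a negligible part of the period.

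To pass from shear to spectrum, we average the periodogram of an observable over the orbits in the $k$-th cylinder. These averages converge weakly to the spectral measure. The next average differs from the $k$-th by the interference between different turns around the $k$-th cylinder, and the shear makes this interference small in $L^1$. So the averages converge in $L^1$, and their limit is a density.

Several ingredients have earlier sources. Shear as a mechanism for mixing goes back to Kochergin \cite{Ko}, and it is used for absolute continuity in \cite{FU,FFK}. Approximation by periodograms of towers is the Riesz product method of rank one theory, see \cite{Bou,Gu}. Obtaining infinite multiplicity from almost orthogonal spectral densities follows \cite{FFK}. The use of slit tori and of very slow equidistribution to create shear with symmetric singularities is due to \cite{CW}. There the two tori are equal. Here they are not, and this is what allows genus two.

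\subsection{Structure of the paper}
Section~\ref{sec:red} recalls the reduction to special flows. Section~\ref{sec:crit} contains the criterion for countable Lebesgue spectrum. The surfaces are constructed in Section~\ref{sec:surf}. In Section~\ref{sec:shear} we compute the shear, verify the criterion and prove the three theorems.

\section{Locally Hamiltonian flows and reduction to special flows}\label{sec:red}

\subsection{Flows and saddles}\label{sec:flows}
The flow of $(\eta,\Omega)$ is generated by the vector field $\xi$ with $\Omega(\xi,\cdot)=\eta$. Its orbits form the measured foliation $\eta=0$. Near a simple saddle $p$ there are coordinates in which $\eta=d(xy)$ and $\Omega=V\,dx\wedge dy$. We set $c(p)=|V(0,0)|$. Reversing or linearly rescaling time affects none of the spectral properties that we consider.

\subsection{Special flows}
Let $Z$ be a finite union of closed transversals, parametrized by $\eta$, which meets every orbit other than the fixed points. The first return map $T$ is an interval exchange on $Z$, and preserves the Lebesgue measure $\lambda$. Let $f$ be the return time and let $S_nf$, $n\in\Z$, be its Birkhoff sums. The flow is isomorphic to the \emph{special flow} $(T^f_t)$, which moves the points of
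\[Z^f=\{(x,r):x\in Z,\ 0\leq r<f(x)\}\]
upwards at unit speed, with $(x,f(x))$ identified with $(Tx,0)$. The invariant measure is $dx\,dr$, and $\|\cdot\|$ denotes the corresponding $L^2$ norm.

Let $\Sigma\subset Z$ be the finite set of \emph{singular points}, those which fall into a saddle before returning. The roof $f$ is bounded away from zero and smooth off $\Sigma$.

\begin{lem}[Logarithmic singularities]\label{lem:roof}
If $u_0\in\Sigma$ falls into the simple saddle $p$, then as $u\to0$
\begin{equation}\label{eq:roof}
f'(u_0+u)=-\frac{c(p)}{u}+O(|u|^{-1/2}),\qquad f^{(r)}(u_0+u)=O(|u|^{-r})\quad(r=2,3).
\end{equation}
\end{lem}

\begin{proof}
Only the passage through a square $[-\epsilon,\epsilon]^2$ around $p$ matters, and the four quadrants are alike. In the first one, the orbit $xy=u$ spends the time $\int_{u/\epsilon}^{\epsilon}|V(x,u/x)|\,dx/x$. Split this integral at $x=\sqrt u$ and substitute $y=u/x$ in the lower part. We get two integrals of the form $G(u)=\int_{\sqrt u}^{\epsilon}W(x,u/x)\,dx/x$, with $W$ smooth and $W(0,0)=c(p)$. Now
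\[G'(u)=-\frac{W(\sqrt u,\sqrt u)}{2u}+\int_{\sqrt u}^{\epsilon}\partial_yW(x,u/x)\,\frac{dx}{x^2}=-\frac{c(p)}{2u}+O(u^{-1/2}).\]
Two more differentiations of the middle expression give the other bounds.
\end{proof}

\section{A criterion for Lebesgue spectrum in special flows}\label{sec:crit}

\subsection{Spectral notions and periodograms}
The spectral measure of $g\in L^2(Z^f)$ is defined by $\langle g\circ T^f_t,g\rangle=\int e^{ist}\,d\sigma_g(s)$. The flow has \emph{countable Lebesgue spectrum} if, on functions of zero mean, it is unitarily equivalent to multiplication by $e^{ist}$ on $L^2(\R,ds;\ell^2)$.

A \emph{tower} $\cT$ with \emph{base} $I$ is a union of disjoint sets $T^lI$, $l_0\leq l<l_1$. Its \emph{height} is $l_1-l_0$ and its \emph{columns} are the orbit segments $(T^lz)_{l_0\leq l<l_1}$, $z\in I$. The \emph{periodogram} of $g$ along $\cT$ is
\[P_\cT[g](s)=\frac1{2\pi}\int_I\bigg|\int_{S_{l_0}f(z)}^{S_{l_1}f(z)}e^{-ist}g(T^f_t(z,0))\,dt\bigg|^2dz .\]
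It does not depend on which of the sets $T^lI$ is taken as the base. For $E\subset Z$ we write $g\one_E$ for the restriction of $g$ to the region above $E$. A sequence of towers $\cT_k$ is \emph{exhausting} if the heights tend to infinity and $\lambda(Z\setminus\cT_k)\to0$.

\begin{lem}[Periodograms]\label{lem:per}
We have $\int P_\cT[g]\,ds=\|g\one_\cT\|^2$ and
\begin{equation}\label{eq:cont}
\|P_\cT[g]-P_\cT[\tilde g]\|_{L^1(\R)}\leq\|g-\tilde g\|\,(\|g\|+\|\tilde g\|).
\end{equation}
If $(\cT_k)$ is exhausting, then $P_{\cT_k}[g]\,ds\to\sigma_g$ weakly.
\end{lem}

\begin{proof}
The first two claims follow from the Plancherel theorem and the Cauchy--Schwarz inequality. Also $\int e^{ist}P_\cT[g]\,ds$ is the integral of $g(T^f_tw)\overline{g(w)}$ over those $w$ whose orbit stays above one column between the times $0$ and $t$. For fixed $t$ and exhausting towers, the measure of the remaining $w$ tends to zero. L\'evy's continuity theorem gives the last claim.
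\end{proof}

\subsection{The criterion}
Fix an exhausting sequence and write $P_k=P_{\cT_k}$. For a compact set $Q\subset\R\setminus\{0\}$ put
\[V_k(g,Q)=\sum_{l\geq k}\|P_{l+1}[g]-P_l[g]\|_{L^1(Q)}.\]

\begin{thm}[Lebesgue criterion via towers]\label{thm:crit}
Let $T$ be ergodic and let $\cD$ be a dense subspace of $L^2(Z^f)$. Assume the following for every compact $Q\subset\R\setminus\{0\}$.
\begin{itemize}
\item[$(L1)$] $V_k(g,Q)<\infty$ for all $g\in\cD$.
\item[$(L2)$] For every $m$ there are a continuous function $W>0$ on $Q$ and, for all large $k$, functions $g_1^k,\dots,g^k_m\in\cD$ such that, for each $\tau\in\mathbb C^m$, the function $g^k=\sum_i\tau_ig^k_i$ satisfies $P_k[g^k]=|\tau|^2W$ on $Q$, and $V_k(g^k,Q)\to0$.
\end{itemize}
Then the special flow has countable Lebesgue spectrum.
\end{thm}

\begin{proof}
By $(L1)$ and Lemma~\ref{lem:per}, for $g\in\cD$ the measure $\sigma_g$ is absolutely continuous on $\R\setminus\{0\}$, and its density is within $V_k(g,Q)$ of $P_k[g]$ in $L^1(Q)$. Absolute continuity away from $0$ passes to $L^2$ limits. By ergodicity, functions of zero mean have no atom at $0$. So they form a direct integral $\int^\oplus H_s\,ds$ on which the flow acts by $e^{ist}$.

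The Gram matrix of the components of $g_1^k,\dots,g_m^k$ in $H_s$ is obtained from the spectral densities by polarization. By $(L2)$, it converges in $L^1(Q)$ to $W(s)$ times the identity. Hence $\dim H_s\geq m$ for almost every $s\in Q$. Since $m$ and $Q$ are arbitrary, the theorem follows.
\end{proof}

We will check $(L1)$ and $(L2)$ with the following standard estimate.

\begin{lem}[Non-stationary phase]\label{lem:phase}
Let $\phi$ be a real $C^3$ function on an interval, with $|\phi'|\geq\Lambda/\Delta$ and $|\phi^{(r)}|\leq\Lambda/\Delta^r$ for $r=2,3$. If $U$ is $C^2$ and compactly supported in the interval, then, with an absolute constant $K$,
\[\Big|\int e^{-is\phi}U\Big|\leq\frac{K}{(s\Lambda)^2}\sum_{r=0}^2\Delta^r\int|U^{(r)}|.\]
\end{lem}

\begin{proof}
The function $w=1/\phi'$ satisfies $|w^{(r)}|\leq3\Delta^{1-r}/\Lambda$ for $r\leq2$. Two integrations by parts turn the integral into $-s^{-2}\int e^{-is\phi}(w(wU)')'$.
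\end{proof}

\section{Translation surfaces with nested large cylinders}\label{sec:surf}

\subsection{Two tori glued along a slit}\label{sec:model}
Let $v=(A,B,C,a,b)$ be a positive vector with $a+b<C$. Let $Z$ be the disjoint union of $X=[-A,C)$ and $Y=[-B,C)$, each of which we also view as a circle. We write its points as $(X,u)$ and $(Y,u)$. The \emph{slit} is the set $\{u\geq0\}$. Let $\sigma$ exchange $(X,u)$ and $(Y,u)$ for $u\geq0$ and fix the other points. Let $R$ rotate $X$ by $a$ and $Y$ by $b$. We set
\[T=T_v=R\circ\sigma.\]
The step from $z$ to $Tz$ has \emph{type} $\alpha$, $\alpha^*$, $\beta$ or $\beta^*$ according to which of the intervals
\[D_\alpha=X\cap[-A,C-a),\quad D_{\alpha^*}=X\cap[C-a,C),\quad D_\beta=Y\cap[-B,C-b),\quad D_{\beta^*}=Y\cap[C-b,C)\]
contains $\sigma z$. The starred steps are those which wrap around the circle.

Form two flat tori from $X\times[0,1]$ and $Y\times[0,1]$ by gluing the top to the bottom by $R$. Cut both along $[0,C]\times\{1/2\}$ and glue the cuts crosswise. The result is a translation surface $M$ of genus two. Its holomorphic form has two simple zeros, $p_1$ at the left end of the cut and $p_2$ at the right end. Thus $\eta=du$ is a closed real-analytic Morse form, and $T$ is the return map of its foliation to the two circles at height $0$. The singular points are $(X,0)$ and $(Y,0)$, which fall into $p_1$, and the endpoints of $X$ and $Y$, which fall into $p_2$.

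The map $(u,y)\mapsto(C-u,1-y)$ of each torus defines the hyperelliptic involution $\iota$ of $M$. It exchanges $p_1$ and $p_2$, preserves $Z$ and reverses the flow. The map $J=\iota\circ T$ of $Z$ preserves $\lambda$ and satisfies $JT=T^{-1}J$, apart from the points on separatrices. On the slit,
\begin{equation}\label{eq:J}
J(X,u)=(Y,C-u),\qquad J(Y,u)=(X,C-u).
\end{equation}
It takes a point at small signed distance $u$ from a singular point of $p_2$ to a point at signed distance $-u$ from a singular point of $p_1$.

\subsection{The parameters}
Put $n_{-2}=4$ and
\[n_k=2^{2^{n_{k-1}}},\qquad \delta_k=n_{k-2}^{-4},\qquad \rho_k=2^{n_{k-2}},\qquad m_k=\delta_kn_{k-1}n_k\in\mathbb N .\]
Note that $\rho_k$ grows faster than every power of $1/\delta_k$.

\begin{lem}[Choice of lengths]\label{lem:par}
There are positive vectors $v_k=(A_k,B_k,C_k,a_k,b_k)$, $k\geq0$, such that, with $d_k=a_k+b_k$,
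\begin{equation}\label{eq:rec}
\begin{gathered}
B_k=A_{k+1},\qquad b_k=a_{k+1},\qquad a_k=B_{k+1}+C_{k+1},\\
C_k=n_kd_k+C_{k+1},\qquad A_k=m_ka_k+B_{k+1}-b_{k+1},
\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:cone}
1\leq\frac{A_k}{m_ka_k}\leq2,\qquad1\leq\frac{B_k}{m_{k+1}b_k}\leq2,\qquad1\leq\frac{C_k}{n_ka_k}\leq3,\qquad1\leq\frac{a_k}{n_{k+1}b_k}\leq4.
\end{equation}
\end{lem}

\begin{proof}
The equations \eqref{eq:rec} define $v_k$ as a linear function of $v_{k+1}$. Assume \eqref{eq:cone} at level $k+1$. Then $b_{k+1}\leq B_{k+1}\leq2\delta_{k+2}n_{k+1}a_{k+1}\leq n_{k+1}a_{k+1}$, which gives the fourth condition at level $k$. The first and third follow from $0\leq B_{k+1}-b_{k+1}\leq a_k$ and $b_k,C_{k+1}\leq a_k$. The second is the first condition at level $k+1$. So the linear map sends each of the non-empty, projectively compact cones \eqref{eq:cone} into the previous one. By compactness there is an infinite compatible sequence.
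\end{proof}

We normalize $A_0+B_0+2C_0=1$, and from now on $T=T_{v_0}$. We write $\lesssim$ for inequalities up to a constant independent of $k$, and all estimates are meant for large $k$. From \eqref{eq:rec} and \eqref{eq:cone} we get $A_k\geq C_k$ and
\begin{equation}\label{eq:sizes}
\frac{\delta_{k+1}}{12}\leq\frac{B_k}{C_k}\leq2\delta_{k+1},\qquad\frac{d_k}{C_k}\leq\frac2{n_k},\qquad\frac{C_k}{a_{k-1}}\to1,\qquad\frac1{C_k}\leq n_{k-1}^2=\delta_{k+1}^{-1/2}.
\end{equation}
In particular $d_k=o(\delta_kC_k)$ and $\delta_{k-1}C_{k-1}\geq\delta_k$.

Define nested sections $Z_k=X_k\sqcup Y_k$ by $X_0=X$, $Y_0=Y$ and
\[X_{k+1}=Y_k\cap[-B_k,C_{k+1}),\qquad Y_{k+1}=X_k\cap[-B_{k+1},C_{k+1}).\]
We keep the coordinate $u$, so that $X_k=[-A_k,C_k)$ and $Y_k=[-B_k,C_k)$.

\begin{lem}[Induction]\label{lem:ind}
Every orbit meets $Z_k$, and the first return map to $Z_k$ is $T_{v_k}$. With $n=n_k$ and $m=m_k$, the steps of level $k+1$ consist of the following steps of level $k$:
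\begin{equation}\label{eq:words}
\alpha\mapsto\beta,\quad\alpha^*\mapsto\beta(\alpha\beta)^{n-1}\alpha\beta^*,\quad\beta\mapsto\alpha(\beta\alpha)^{n-1}\beta\alpha^*\alpha^m,\quad\beta^*\mapsto\alpha(\beta\alpha)^{n-1}\beta\alpha^*\alpha^{m-1}.
\end{equation}
In particular a step of level $k$ and type $\omega$ has a fixed duration $y_k(\omega)$. For $1\leq l<y_k(\omega)$, the map $T^l\sigma$ translates the level $k$ interval $D_\omega$ onto a subinterval of $X$ or $Y$ which is disjoint from $Z_k$.
\end{lem}

\begin{proof}
We pass from level $k$ to level $k+1$. Omit the index $k$ and put $s=C_{k+1}$, $b'=b_{k+1}$. Then $C=nd+s$, $A=ma+(a-s)-b'$ and $b<s<a-b'$. Let $z\in Z_{k+1}$.

Suppose that $\sigma z=(Y,u)$ with $-B\leq u<s$. The first step leads to $(Y,u+b)$, which is in $X_{k+1}$ if $u+b<s$. Otherwise the orbit alternates between the two circles and advances by $d$ every two steps. After $n$ such pairs it has wrapped around $Y$, at the last step, and arrives at $(Y,u+b-B-s)\in X_{k+1}$.

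Suppose that $\sigma z=(X,u)$ with $s-a\leq u<s$. The first step leads to $(X,u+a)$. After $n$ pairs of steps the orbit has wrapped around $X$, at the last step, and arrives at $(X,u+a-s-A)=(X,u+b'-ma)$. It then advances by $a$ until it enters $Y_{k+1}$. It does so at $u+b'$ if $u+b'<s$, and at $u+b'-a$ otherwise.

This gives the return map and \eqref{eq:words}. Every point of $Z_k$ advances until it wraps around or enters $Z_{k+1}$, and after wrapping it reaches $Z_{k+1}$. Finally, the points of one type follow the same word. Before returning they cannot lie on both sides of $u=0$, since $Z_{k+1}$ contains a neighbourhood of both points with $u=0$. This proves the last claim by induction.
\end{proof}

Put $h_k=y_k(\alpha)+y_k(\beta)$. From \eqref{eq:words} and induction,
\begin{equation}\label{eq:heights}
y_k(\beta^*)\leq y_k(\beta),\qquad y_k(\alpha^*)\leq h_k,\qquad y_{k+1}(\alpha)=y_k(\beta),\qquad n_kh_k\leq y_{k+1}(\beta).
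\end{equation}

\begin{lem}\label{lem:noconn}
The form $\eta$ has no saddle connections.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:ind}, if $z$ is an interior point of the level $k$ interval $D_\omega$, then $T^l\sigma z\notin\Sigma$ for $1\leq l<y_k(\omega)$. Take $\omega\in\{\alpha,\beta\}$, so that $y_k(\omega)\to\infty$. The points $z=(X_k,0)$ and $(Y_k,0)$ show that no connection starts at $p_1$. The points $z=(X_k,-a_k)$ and $(Y_k,-b_k)$, which return to $u=0$, show that none ends at $p_1$. Connections from $p_2$ to itself are then excluded by $\iota$.
\end{proof}

\subsection{The cylinders}\label{sec:cyl}
Inside the slit of level $k$, the steps $\beta$ and $\alpha$ alternate and $T^{h_k}$ adds $d_k$ to the coordinate. Let $\cT_k$ be the tower of height $h_k$ over $X_k\cap(0,C_k-d_k)$. It is the trace of a cylinder whose direction is almost vertical. For $x\in Z$, let $u_k(x)$ be the coordinate of the last visit of $x$ to $Z_k$ at a time $\leq0$. The \emph{bulk} of the cylinder is
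\[\cC_k(\delta)=\{x:\delta C_k<u_k(x)<(1-\delta)C_k\}.\]
Let $\cT_k^*$ be the tower of height $(n_k-2)h_k$ over $X_k\cap[a_k,a_k+d_k)$. Each of its columns is made of consecutive columns of $\cT_k$ and crosses the cylinder from left to right.

\begin{lem}[Nested large cylinders]\label{lem:cyl}
For large $k$ the following hold.
\begin{itemize}
\item[$(a)$] $\lambda(Z\setminus\cT_k)\lesssim\delta_k$. In particular $h_kC_k\to1$.
\item[$(b)$] Let $\delta\geq\delta_k/2$. Then $\cC_k(\delta)$ is at distance at least $\delta C_k/2$ from $\Sigma$. If $\gamma\subset\cC_k(\delta)$ is an orbit segment with $h_k$ points, then
\[\sum_{x\in\gamma}\dist(x,\Sigma)^{-r}\lesssim(\delta C_k)^{-r}\quad(r=2,3),\qquad\sum_{x\in\gamma}\dist(x,\Sigma)^{-1/2}\lesssim h_k/\delta.\]
\item[$(c)$] $\cC_k(\delta_k)\subset\cT^*_k$. Each column of $\cT_{k+1}$ contains exactly one column of $\cT_k^*$, starting at its $y_k(\alpha)$-th iterate. The rest of it is disjoint from $\cC_k(\delta_k)$.
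\end{itemize}
\end{lem}

\begin{proof}
$(a)$ The complement of $\cT_k$ consists of the first return segments which start from $\{u<0\}$ in $X_k$ or $Y_k$, or from a subset of the slit of length $2d_k$. By \eqref{eq:heights} its measure is at most $h_{k-1}B_{k-1}+h_kB_k+2h_kd_k$. Now use $h_k(C_k-d_k)\leq1$ and \eqref{eq:sizes}.

$(b)$ Consider the \emph{floors} $T^l(X_k\cap(0,C_k-b_k))$, $0\leq l<y_k(\beta)$, and $T^l(Y_k\cap(0,C_k-a_k))$, $0\leq l<y_k(\alpha)$. They are disjoint intervals without singular points, and $u_k$ is an isometric coordinate on each of them. A point of $\cC_k(\delta)$ is at distance at least $\delta C_k/2$ from the ends of its floor. The points of $\gamma$ lie in distinct floors. So they are $\delta C_k/2$-separated from each other and from $\Sigma$, which gives the sums.

$(c)$ The tower $\cT_k^*$ contains all columns of $\cT_k$ with initial coordinate in $[a_k,C_k-2d_k]$. A column of $\cT_{k+1}$ starts at $(Y_k,u)$ with $0<u<C_{k+1}$, and next visits $Z_k$ at $(X_k,u+a_k)$, in the base of $\cT_k^*$. By the proof of Lemma~\ref{lem:ind}, outside this column of $\cT_k^*$ it has $u_k<d_k$ or $u_k>C_k-2d_k$.
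\end{proof}

As base of $\cT_k$ we will use its \emph{middle floor}
\[I_k=T^{n_{k-1}h_{k-1}/2}\big(X_k\cap(0,C_k-d_k)\big).\]
On $I_k$ we have $|u_{k-1}-C_{k-1}/2|\leq d_{k-1}$.

\subsection{Cyclic covers}\label{sec:cover}
Fix $q\geq1$ and a map $\zeta$ from the four types to $\Z/q\Z$. Take $q$ copies of the rectangles $X\times[0,1]$ and $Y\times[0,1]$, and glue the cuts within each copy. Glue the part of the top of copy $i$ above $D_\omega$ to the bottom of copy $i+\zeta(\omega)$. Glue the right side of copy $i$ to the left side of copy $i+\zeta(\alpha^*)-\zeta(\alpha)$ for $X$, and of copy $i+\zeta(\beta^*)-\zeta(\beta)$ for $Y$. This defines an unramified cyclic cover $M_q$ of $M$. Its return map is
\[(z,i)\mapsto(Tz,i+\zeta(\text{type of }z))\quad\text{on }Z\times\Z/q\Z.\]
We call $i$ the \emph{sheet}. Let $\zeta_k(\omega)$ be the change of sheet along a step of level $k$ and type $\omega$. Put $e_k=\zeta_k(\alpha)+\zeta_k(\beta)$.

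\begin{lem}[Ergodic covers]\label{lem:erg}
For every $q\geq1$ there is $\zeta$ for which the lifted map is ergodic.
\end{lem}

\begin{proof}
By \eqref{eq:words}, $\zeta_{k+1}$ determines successively $\zeta_k(\beta)$, $\zeta_k(\alpha)$, $\zeta_k(\alpha^*)$ and $\zeta_k(\beta^*)$. So $\zeta\mapsto\zeta_k$ is a bijection of $(\Z/q\Z)^4$. Hence for each $k$ some $\zeta$ has $e_k=1$, and one $\zeta$ does so for infinitely many $k$. For these $k$, the interval $X_k\cap(0,C_k-qd_k)$ in sheet $0$ is the base of a tower of height $qh_k$. It consists of short intervals and has almost full measure. An invariant set has the same density in all these intervals. By the Lebesgue density theorem, it is null or conull.
\end{proof}

Fix such a $\zeta$. Then $M_q$ is connected, has genus $q+1$, and its foliation has $2q$ simple saddles and no saddle connections. Since $\iota$ acts by $-1$ on $H_1(M,\Z)$, it lifts to $M_q$, and so does $J$. From now on $Z,T,J,\Sigma$ denote the lifted objects. The sets and towers of \S\ref{sec:cyl} are replaced by their preimages, with the same heights. Lemma~\ref{lem:cyl} remains true.

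\section{Logarithmic singularities, symmetries and shear}\label{sec:shear}

Let $f$ be a roof over $T$ which is bounded away from zero, smooth off $\Sigma$ and satisfies \eqref{eq:roof}. Let $c_i$ be the constant of the saddle above $p_1$ in sheet $i$. Let $c'_i$ be the constant of the saddle which the lift of $\iota$ sends to it. We consider the condition
\begin{equation}\label{eq:N}
\sum_ix_ic_i\neq\sum_ix_i'c_i'\quad\text{for all }x,x'\in\Z^q\text{ with }\sum_ix_i=\sum_ix'_i\neq0.
\end{equation}
It holds if the $2q$ constants are rationally independent. It also holds if all $c_i$ have one value and all $c_i'$ have a different one. The main theorems will follow from the next statement.

\begin{thm}\label{thm:sf}
If \eqref{eq:N} holds, then $(T^f_t)$ has countable Lebesgue spectrum. If $q=1$ and $c_0=c_0'$, then it has purely singular spectrum.
\end{thm}

Implied constants may now depend on $f$ and $q$.

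\subsection{Hyperelliptic symmetry}
Let $\ell(u)$ be an even function, smooth for $u\neq0$, equal to $-\log|u|$ near $0$ and supported in a small neighbourhood of $0$. Define $\psi_c=c_i\ell'(u)$ on both circles of sheet $i$, and $\psi_{c'}$ in the same way. By \eqref{eq:roof} and the last property of $J$ in \S\ref{sec:model},
\begin{equation}\label{eq:split}
f'=\psi_c-\psi_{c'}\circ J+O\big(\dist(\cdot,\Sigma)^{-1/2}\big).
\end{equation}
So the contribution of $p_2$ along an orbit segment $\gamma$ is minus a contribution of $p_1$ along the orbit segment $J\gamma$. The next lemma locates $J\gamma$. Let $J_k$ be defined on the slit of $Z_k$ by \eqref{eq:J}, with $X_k,Y_k,C_k$ in place of $X,Y,C$.

\begin{lem}[The involution reflects every cylinder]\label{lem:sym}
For $q=1$ there is an integer $0\leq t_k\leq2h_k$ such that $J=T^{t_k}J_k$ on the slit of $Z_k$. Consequently, for every $q$ and large $k$,
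\[|u_k(Jx)-(C_k-u_k(x))|\leq3d_k\quad\text{for }x\in\cC_k(\delta_k).\]
\end{lem}

\begin{proof}
Let $z$ be in the slit of $Z_{k+1}$, with coordinate $u$. The points $J_{k+1}z$ and $J_kz$ lie on the same circle. Their coordinates are $C_{k+1}-u$ and $C_k-u=C_{k+1}-u+n_kd_k$. Hence $J_kz=T^{n_kh_k}J_{k+1}z$. The first claim follows with $t_k=\sum_{l<k}n_lh_l$, which is at most $2h_k$ by \eqref{eq:heights}.

For the second claim, project to $M$ and write $x=T^lz$ with $z$ in the slit of $Z_k$ and $0\leq l<h_k$. Then $Jx=T^{t_k-l}J_kz$, and $u_k$ changes by $d_k$ every $h_k$ iterates.
\end{proof}

\subsection{Shear across the cylinders}

\begin{prop}[Shear]\label{prop:shear}
Assume \eqref{eq:N}. There is $c_*>0$ with the following property for large $k$. If $z\in I_k$, $j\geq1$ and $\gamma=(T^lz)_{0\leq l<jh_k}$ is contained in $\cC_k(\delta_k)$, then
\[|S_{jh_k}f'(z)|\geq c_*\,\frac{j\rho_k}{C_k},\qquad|S_{jh_k}f^{(r)}(z)|\lesssim\frac{j}{(\delta_kC_k)^r}\quad(r=2,3).\]
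\end{prop}

\begin{proof}
The upper bounds follow from Lemma~\ref{lem:cyl}$(b)$. For the lower bound, let $a,b,d,B$ denote the parameters of level $k-1$ and put $L=\log(B/a)$. By \eqref{eq:cone} and \eqref{eq:sizes},
\[L\asymp\log n_{k-1}\asymp\rho_k,\qquad 1/a\asymp h_k\asymp1/C_k,\qquad1/B\lesssim\delta_k^{-2}.\]
By Lemma~\ref{lem:sym}, both $\gamma$ and $J\gamma$ are orbit segments with $jh_k$ points which lie in $\cC_k(\delta_k/2)$ and have their endpoints in $\cC_{k-1}(1/4)$. Steps 1 and 2 use only these properties.

\smallskip
\noindent{\it Step 1 (close passages).} The segment visits $Y_k$ exactly $j$ times, and the sheet increases by $e_k$ from one visit to the next. Such a visit is a point $(X_{k-1},u_0)$ in some sheet $i$, with $u_0$ and $a-u_0$ both at least $\delta_kC_k/2$. At this point the orbit enters the slit of level $k-1$.

All points with $|u|<B$ belong to $Z_{k-1}$. The segment avoids $Y_{k-1}\cap\{u<0\}=X_k\cap\{u<0\}$. So, by the proof of Lemma~\ref{lem:ind}, its points with $|u|<B$ form $j$ blocks, one around each visit to $Y_k$. The blocks are complete because the endpoints lie in $\cC_{k-1}(1/4)$. The block around $(X_{k-1},u_0)$ consists of the terms with $|u|<B$ of three progressions:
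\[
\begin{array}{lll}
(X_{k-1},\,u_0-la)&\text{in sheet }i-l\zeta_{k-1}(\alpha),&l\geq1,\\
(X_{k-1},\,u_0+ld)&\text{in sheet }i+le_{k-1},&l\geq0,\\
(Y_{k-1},\,u_0+b+ld)&\text{in sheet }i+\zeta_{k-1}(\beta)+le_{k-1},&l\geq0.
\end{array}
\]
One progression lies to the left of the saddle, and two lie to the right.

\smallskip
\noindent{\it Step 2 (harmonic sums).} On a block, $\psi_c$ is $-1/u$ times the constant of the sheet. Along each progression this constant is $q$-periodic in $l$. By summation by parts it can be replaced by its mean, with an error $O(h_k/\delta_k)$. Also $L(1/a-1/d)\leq L/(n_ka)\lesssim h_k$. Hence the block contributes
\[\frac La\,\mu_i(c)+O(h_k/\delta_k),\]
where $\mu_i(c)$ is the mean of the constants along the first progression minus the means along the other two. Thus $\mu_i$ is a linear form whose coefficients lie in $q^{-1}\Z$ and have sum $-1$. It depends only on $i$ and $\zeta_{k-1}$. Every point outside the blocks contributes $O(1/B)=O(\delta_k^{-2})$. If the first visit to $Y_k$ is in sheet $i$, we obtain
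\[\sum_{x\in\gamma}\psi_c(x)=\frac La\sum_{l=0}^{j-1}\mu_{i+le_k}(c)+O(jh_k\delta_k^{-2}).\]

\smallskip
\noindent{\it Step 3 (the two saddles).} The same formula holds for $\psi_{c'}$ along $J\gamma$, with some sheet $i'$. By \eqref{eq:split} and Lemma~\ref{lem:cyl}$(b)$,
\[S_{jh_k}f'(z)=\frac La\,\Theta_j+O(jh_k\delta_k^{-2}),\qquad\Theta_j=\sum_{l=0}^{j-1}\big(\mu_{i+le_k}(c)-\mu_{i'+le_k}(c')\big).\]
For $q=1$ this is simply $\Theta_j=j(c_0'-c_0)$. In general, \eqref{eq:N} gives $\Theta_j\neq0$ for all $j\geq1$, and $\Theta_{j+q}=\Theta_j+\Theta_q$. Only finitely many sequences $(\Theta_j)_{j\geq1}$ can occur as $k,i,i'$ vary. So $|\Theta_j|\gtrsim j$. Since $\delta_k^{-2}=o(\rho_k)$, the main term dominates.
\end{proof}

\subsection{Convergence of the periodograms}
Let $\cD$ be the space of smooth functions with compact support in $\{(x,r):x\notin\Sigma,\ 0<r<f(x)\}$. For $g\in\cD$ put
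\[\cN_k(g)=\|g\|+C_k\|\partial_xg\|+C_k^2\|\partial_x^2g\|.\]
This is non-increasing in $k$. Choose a smooth function $\chi_k:Z\to[0,1]$ of the coordinate $u_k$ which vanishes outside $\cC_k(2\delta_k)$, equals $1$ on $\cC_k(3\delta_k)$, and satisfies $|\chi_k^{(r)}|\lesssim(\delta_kC_k)^{-r}$ for $r\leq2$. By Lemma~\ref{lem:cyl}$(a)$,
\begin{equation}\label{eq:cut}
\lambda\{\chi_k\neq1\}\lesssim\delta_k.
\end{equation}

\begin{prop}[From one cylinder to the next]\label{prop:step}
Assume \eqref{eq:N} and let $Q\subset\R\setminus\{0\}$ be compact. For large $k$ and all $g\in\cD$, with a constant depending also on $Q$,
\[\|P_{k+1}[g]-P_k[g]\|_{L^1(Q)}\lesssim\|g\|\,\|(1-\chi_k\chi_{k-1})g\|+\|g\one_{Z\setminus\cT_{k+1}}\|^2+\frac{\cN_k(g)^2}{(\rho_k\delta_k)^2}.\]
\end{prop}

\begin{proof}
Write $h=h_k$, $\Delta=\delta_kC_k$ and $\tilde g=\chi_k\chi_{k-1}g$. By \eqref{eq:cont}, replacing $g$ by $\tilde g$ on the left costs the first term on the right.

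\smallskip
\noindent{\it Step 1 (one crossing).} The function $\tilde g$ is supported above $\cC_k(\delta_k)$. By Lemma~\ref{lem:cyl}$(c)$, $P_{k+1}[\tilde g]$ is the integral defining $P_{\cT_k^*}[\tilde g]$, taken over a subset of the base. So $P_{k+1}[\tilde g]\leq P_{\cT_k^*}[\tilde g]$ everywhere. By Lemma~\ref{lem:per}, the difference has integral $\|\tilde g\one_{Z\setminus\cT_{k+1}}\|^2$. This accounts for the second term. It remains to compare $P_{\cT_k^*}[\tilde g]$ with $P_k[\tilde g]$.

\smallskip
\noindent{\it Step 2 (interference between turns).} For $z\in I_k$ put
\[F(z,s)=\sum_le^{-isS_lf(z)}\int e^{-isr}\,\tilde g(T^lz,r)\,dr,\]
where $T^lz$ runs over the column of $\cT_k$ through $z$. Then $2\pi P_k[\tilde g]=\int_{I_k}|F|^2dz$. In each sheet, $F$ is smooth in $z$ and has compact support in the interval $I_k'=I_k\cap\cC_k(3\delta_k/2)$.

A column of $\cT_k^*$ is a sequence of columns of $\cT_k$, through points $z,T^hz,T^{2h}z,\dots$ of $I_k$. Expanding the square in the definition of $P_{\cT_k^*}$ gives
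\begin{equation}\label{eq:exp}
P_{\cT_k^*}[\tilde g]-P_k[\tilde g]=\frac1\pi\operatorname{Re}\sum_{j\geq1}E_j,\qquad E_j(s)=\int e^{-isS_{jh}f(z)}F(T^{jh}z,s)\overline{F(z,s)}\,dz.
\end{equation}
The integral is over the $z\in I'_k$ with $u_k(z)+jd_k<(1-3\delta_k/2)C_k$. In each sheet these points form an interval on which $T^{jh}$ is a translation. The amplitude has compact support in this interval, and the orbit segment from $z$ to $T^{jh}z$ lies in $\cC_k(\delta_k)$.

\smallskip
\noindent{\it Step 3 (the amplitude varies slowly).} We claim that
\begin{equation}\label{eq:amp}
\int_Q\int_{I_k}|\Delta^r\partial_z^rF(z,s)|^2\,dz\,ds\lesssim\cN_k(g)^2\qquad(r=0,1,2).
\end{equation}
Only the $l$ with $T^lz\in\cC_{k-1}(\delta_{k-1})$ contribute to $F$. By Lemma~\ref{lem:cyl}$(c)$ at level $k-1$, the coordinate $u_{k-1}$ increases along this part of the column, and $z$ lies in its middle. So the whole orbit segment between $z$ and $T^lz$ is in $\cC_{k-1}(\delta_{k-1})$. Its distance from $\Sigma$ is at least $\delta_{k-1}C_{k-1}/2\geq\delta_k/2$. Therefore
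\[|S_lf^{(r)}(z)|\lesssim h\,\delta_k^{-r}\lesssim\Delta^{-r}\qquad(r=1,2).\]
The derivatives of $\chi_k\chi_{k-1}$ satisfy the same bounds. Differentiate $F$ term by term. We find that $\Delta^r\partial_z^rF$ is a polynomial in $s$ of degree at most $r$. Its coefficients are Fourier transforms, along the orbit above the column, of functions bounded by a constant times $|g|+C_k|\partial_xg|+C_k^2|\partial^2_xg|$. The Plancherel theorem gives \eqref{eq:amp}.

\smallskip
\noindent{\it Step 4 (the phase varies quickly).} Since $\rho_k\delta_k\to\infty$, Proposition~\ref{prop:shear} shows that $\phi=S_{jh}f$ satisfies the assumptions of Lemma~\ref{lem:phase} with $\Lambda=c_*j\rho_k\delta_k$. Apply that lemma to $E_j(s)$ and integrate over $Q$. By the Leibniz rule, the Cauchy--Schwarz inequality and \eqref{eq:amp},
\[\|E_j\|_{L^1(Q)}\lesssim\frac{\cN_k(g)^2}{(j\rho_k\delta_k)^2}.\]
Summing over $j$ in \eqref{eq:exp} gives the third term.
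\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:sf}]
We apply Theorem~\ref{thm:crit}. The map $T$ is ergodic by Lemma~\ref{lem:erg}, and $(\cT_k)$ is exhausting by Lemma~\ref{lem:cyl}$(a)$. Put $H(g)=\sup_x\int|g(x,r)|^2dr$, so that $\|g\one_E\|^2\leq H(g)\lambda(E)$.

For fixed $g\in\cD$, Proposition~\ref{prop:step} and \eqref{eq:cut} bound $\|P_{k+1}[g]-P_k[g]\|_{L^1(Q)}$ by a constant times $\delta_{k-1}^{1/2}+(\rho_k\delta_k)^{-2}$. This is summable, so $(L1)$ holds.

For $(L2)$, fix $Q$ and $m$. Choose orthonormal functions $\theta_1,\dots,\theta_m\in C_c^\infty(1/4,3/4)$. Choose $w\in C^\infty_c(0,\inf f)$ whose Fourier transform $\hat w$ has no zeros on $Q$; a sufficiently narrow bump will do. Define
\[g_i^k(z,r)=C_k^{-1/2}\,\theta_i(u_k(z)/C_k)\,w(r)\]
for $z$ in the part of $I_k$ in sheet $0$, and $g_i^k=0$ elsewhere. For fixed $\tau$, the function $g=\sum\tau_ig_i^k$ satisfies $P_k[g]=|\tau|^2|\hat w|^2/2\pi$. Moreover
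\[\cN_l(g)\lesssim1\quad(l\geq k),\qquad H(g)\lesssim C_k^{-1}\leq\delta_{k+1}^{-1/2},\]
and $\chi_k=\chi_{k-1}=1$ on the support of $g$. So only the cutoffs and towers of levels $l>k$ produce errors. For these levels, both $\|(1-\chi_l)g\|^2$ and $\|g\one_{Z\setminus\cT_l}\|^2$ are $\lesssim\delta_{k+1}^{-1/2}\delta_l\leq\delta_l^{1/2}$. Proposition~\ref{prop:step} now gives
\[V_k(g,Q)\lesssim\sum_{l>k}\delta_l^{1/4}+\sum_{l\geq k}(\rho_l\delta_l)^{-2}\longrightarrow0.\qedhere\]
\end{proof}

\subsection{Isomorphic saddles and exponential tails}
We use the following criterion.

\begin{thm}[{\cite[Theorem 3.1]{CFKU}}]\label{thm:CFKU}
Let $T$ be an automorphism of a probability space, and let $f$ be an integrable roof with $\inf f>0$. Let $(h_k)$ be a rigidity sequence for $T$. Suppose that there are sets $G_k$ of measure tending to one, real numbers $s_k$ and constants $K,\kappa>0$ such that $\{x\in G_k:|S_{h_k}f(x)-s_k|\geq t\}$ has measure at most $Ke^{-\kappa t}$ for all $k$ and $t\geq0$. Then the special flow has singular spectrum.
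\end{thm}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:sf}]
We follow \cite[Section 4]{CFKU} and omit the index $k$ on $b,d,C,h$. Write $f=f_0+f_1$ with $f_0=c_0(\ell+\ell\circ J)$. Then $f_0\circ J=f_0$, and $f_1$ has bounded variation. For $z=(X_k,u)$ with $0<u<C-d$, put $\varrho(u)=\min(u,C-d-u)$ and $\Phi(u)=S_hf_0(z)$. The tower $\cT_k$ consists of disjoint intervals of length $C-d$ without singular points. Hence
\begin{equation}\label{eq:two}
\sum_{0\leq l<h}|f_0'(T^lz)|\lesssim\frac1{\varrho(u)}+\frac{\log h}C,\qquad|\Phi''(u)|\lesssim\frac1{\varrho(u)^2}.
\end{equation}
Let $\varrho(u)\geq10d$ and $|l|\leq3h$. We have $T^hz=(X_k,u+d)$ and $d\log h/C\to0$. So \eqref{eq:two} gives
\begin{equation}\label{eq:shift}
S_hf_0(T^lz)-\Phi(u)=S_lf_0(T^hz)-S_lf_0(z)=O(1).
\end{equation}
By Lemma~\ref{lem:sym}, $JT^{h-1}z=T^l(X_k,C-u-b)$ for some $|l|\leq3h$. Also $\Phi(u)=S_hf_0(JT^{h-1}z)$. Thus $\Phi(C/4)-\Phi(3C/4-b)=O(1)$, and $\Phi'=O(1/C)$ at some point in between. Integrating \eqref{eq:two} twice, we get $|\Phi(u)-\Phi(C/2)|\lesssim\log(C/\varrho(u))$.

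Let $G_k$ be the union of the columns with $\varrho(u)\geq10d$, so that $\lambda(G_k)\to1$. On $G_k$ the map $T^h$ is the translation by $d$, so $(h_k)$ is a rigidity sequence. The oscillation of $S_hf_1$ on $G_k$ is at most twice the variation of $f_1$, because the floors are disjoint. With \eqref{eq:shift}, this gives $|S_hf-s_k|\lesssim\log(C/\varrho(u))$ on the column over $u$, for a suitable constant $s_k$. The tails are therefore exponential, and Theorem~\ref{thm:CFKU} applies.
\end{proof}

\subsection{Final arguments}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Take the form $\eta$ on $M=M_1$. It has no saddle connections by Lemma~\ref{lem:noconn}. By Lemma~\ref{lem:roof}, for every $\Omega$ the flow is a special flow over $T$ to which Theorem~\ref{thm:sf} applies. For $q=1$, condition \eqref{eq:N} says that $c(p_1)\neq c(p_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
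Multiply a real-analytic area form on $M$ by a positive real-analytic function so that $c(p_1)\neq c(p_2)$. Pull back this form and $\eta$ to $M_q$, where $q=g-1$. Then \eqref{eq:N} holds, and Theorem~\ref{thm:sf} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We use the following standard facts; see \cite{Yo} for Rauzy--Veech induction. Consider an oriented measured foliation in genus $g$ with only simple saddles and no saddle connections.
\begin{itemize}
\item It has a transversal issuing from a saddle whose return map exchanges $4g-3$ intervals. The permutation $\pi$ and the length vector $\nu$ determine the measured foliation up to homeomorphism. Rauzy--Veech induction only shortens the transversal.
\item The lengths are the periods of the closed form over a basis of the homology relative to the saddles. Adding small closed forms which vanish near the saddles realizes all nearby length vectors, with the same $\pi$ \cite{Ka73}.
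\item All permutations obtained in this way lie in one Rauzy class. Indeed, the stratum $\mathcal H(1,\dots,1)$ is connected \cite{KZ}, and a Rauzy class is determined by the component of the stratum and the order of the marked zero \cite{Bo}.
\item The length vectors which follow a given finite Rauzy path form a cone, which the induction maps onto the whole positive cone. Along the path of almost every $\nu$, these cones shrink to a ray \cite{Ve}.
\end{itemize}

Let $(\pi_0,\nu_0)$ represent $\eta_0$, and let $(\pi_*,\nu_*)$ represent the foliation of $M_{g-1}$. Choose a path from $\pi_0$ whose cone is projectively as close to $\nu_0$ as we wish, and prolong it until it ends at $\pi_*$. Pulling back $\nu_*$ and rescaling, we find $\nu$ close to $\nu_0$ which induces to a multiple of $(\pi_*,\nu_*)$. So there is a closed form $\eta$ close to $\eta_0$ whose measured foliation is homeomorphic to a multiple of that of $M_{g-1}$. In particular it has no saddle connections.

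Next, pull back $\eta$ by a diffeomorphism close to the identity which fixes the saddles. This divides each $c(p)$ by the Jacobian at $p$. We can therefore make the constants $c(p)$ rationally independent.

The homeomorphism carries the section $Z$ to a union of closed topological transversals which avoid the saddles. Sliding them along the leaves makes them smooth and does not change the return map. Thus, up to a linear change of time, the flow of $(\eta,\Omega)$ is a special flow over $T$. Its roof satisfies \eqref{eq:roof} by Lemma~\ref{lem:roof}, and \eqref{eq:N} holds. Theorem~\ref{thm:sf} completes the proof.
\end{proof}

\end{document}
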